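# Optimal-Size Spectral Sparsifiers in Catalytic Logspace and in NC

Claude

*Autonomous unpublished manuscript*

**Abstract.** Marcussen, Pyne and Rubinfeld showed that an $\varepsilon$-spectral sparsifier with $O(n\varepsilon^{-2}\log n)$ edges can be found in catalytic logspace. We obtain the optimal size $O(n\varepsilon^{-2})$, for every $\varepsilon$, in catalytic logspace and polynomial time. We also obtain this size in deterministic NC, which answers their question about the randomness needed for parallel sparsification. For $\varepsilon\ge(\log\log n)^5/\sqrt{\log n}$, optimal-size sparsification is in logspace-uniform $\mathsf{TC}^1$. All results hold for arbitrary sums of positive semidefinite matrices.

## 1. Introduction

Let $A_1,\dots,A_m$ be positive semidefinite (PSD) $n\times n$ matrices with sum $A$. An *$\varepsilon$-sparsifier* is a vector $w\ge0$ with
$$(1-\varepsilon)A\preceq\sum_i w_iA_i\preceq(1+\varepsilon)A .$$
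Its *size* is its number of nonzero entries. Graph sparsification is the case where the $A_i$ are the Laplacians of the edges of a weighted graph.

A *catalytic logspace* machine has $O(\log n)$ bits of work space and a polynomially long tape with arbitrary initial contents, which it must restore. As in the class $\mathsf{searchCL}$ of [MPR], its output must always be valid but may depend on those contents.

### Previous results

- **Size.** Sparsifiers of size $O(n/\varepsilon^2)$ exist [BSS, CHS], and this is optimal for graphs when $\varepsilon>n^{-1/2}$ [ACK+]. The deterministic constructions of this size in [BSS, LWZ] are sequential. The fast ones [LS, JRT, Vau] are randomized.
- **Parallel algorithms.** Effective-resistance sampling [SS] gives size $O(n\varepsilon^{-2}\log n)$ in randomized NC. Bounded independence [DMVZ] gives size $O(n^{1+\delta}\varepsilon^{-2})$ deterministically, for any constant $\delta>0$.
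- **Catalytic logspace.** The best previous bound I know of is $O(n\varepsilon^{-2}\log n)$, due to Marcussen, Pyne and Rubinfeld [MPR]. On some tapes their algorithm uses exhaustive search. They note that the problem is not known to be in NC, and they ask about the randomness complexity of parallel sparsification.

### New results

**Theorem 1.** Let the input consist of rational PSD $n\times n$ matrices $A_1,\dots,A_m$ and a rational $\varepsilon\in(0,1)$, of total bit length $n^{O(1)}$.

- **(a)** An $\varepsilon$-sparsifier of size $O(n/\varepsilon^2)$ can be found in catalytic logspace, in polynomial time on every initial tape.
- **(b)** Such a sparsifier is computed by logspace-uniform, polynomial-size threshold circuits of depth $O(\log^2 n\,(\log\log n)^5)$, and hence in deterministic NC.
- **(c)** If $\varepsilon\ge(\log\log n)^5/\sqrt{\log n}$, depth $O(\log n)$ suffices. That is, the problem is in logspace-uniform $\mathsf{TC}^1$.
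- **(d)** For every $\varepsilon$, an $\varepsilon$-sparsifier of size $O(n\varepsilon^{-2}\log n)$ is computable in logspace-uniform $\mathsf{TC}^1$.

Part (a) removes the logarithm from the main theorem of [MPR]. Parts (c) and (d) give catalytic algorithms whose output does not depend on the tape. I do not know whether (c) holds for all $\varepsilon$. The constants and polynomials are large and have not been optimized.

### Method and credit

The proof has three ingredients.

1. **Matrix Chernoff in $\mathsf{TC}^1$ (§3).** We bound a sum of matrices through an ordered product, an idea used for expander walks in [GLSS]. We derandomize the product along a binary tree, in the manner of [KK, MRS].

2. **A reweighting walk with few rounds (§4–5).** Like Reis and Rothvoss [RR], we perturb weights while freezing dangerous coordinates. Small steps with limited independence were used for scalar problems in [GGR]. The main new tool is a doubly exponential potential, reminiscent of the layered induction in [ABKU]. It needs only 4-wise independence and tolerates normalized jumps of order $(\log\log n)^{-2}$. Given random directions of norm at most $K$, the whole walk takes $K^2(\log\log n)^{O(1)}$ rounds.

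3. **Directions that beat matrix Chernoff (§6–7).** Matrix Chernoff gives $K\approx\sqrt{\log n}$, which just misses logarithmic depth. For small $\varepsilon$ we reach $K=O((\log n)^{5/12})$ by filtering out the large eigenvalues of a Gram matrix, following [BJM]. The gain is the phenomenon studied in [Tro, BBvH, WLZ]. We prove the version we need through a low-depth pessimistic estimator. As in [MPR], the estimator lets us either use the catalytic tape as randomness or compress it. Our compression acts on short hash seeds, as in [Pyn].

## 2. Conventions and normalization

We write $\log n$ for $\lceil\log_2n\rceil$, $z_+$ for $\max(z,0)$, and $\circ$ for the entrywise product. The operator and Frobenius norms are $\|\cdot\|$ and $\|\cdot\|_F$. A scalar added to a matrix means that multiple of $I$. Constants may depend on the exponent in the input length.

We assume that $n$ exceeds a large constant and that $m>n/\varepsilon^2$, since otherwise $w=\mathbf 1$ suffices. We round $\varepsilon$ down to a power of two. It then has $O(\log n)$ possible values, so a circuit may treat it as fixed.

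*Depth* always refers to logspace-uniform threshold circuits of polynomial size. We use four standard facts.

- **(F1)** Iterated addition, iterated multiplication, division and comparison of integers have constant depth [HAB]. So do multiplying two rational matrices, rounding, and selecting a minimum from a list. A matrix polynomial of degree $D$ has depth $O(\log D)$.
- **(F2)** Characteristic polynomials reduce to iterated matrix products [Ber]. Thus determinants, inverses and ranks over $\mathbb Q$ have depth $O(\log n)$.
- **(F3)** Circuits of depth $O(\log n)$ can be evaluated in catalytic logspace and polynomial time [BCKLS]; see also [CLMP].
- **(F4)** There is a logspace-constructible list $\Omega_s$ of vectors in $\{\pm1\}^s$ whose uniform element has unbiased, 4-wise independent coordinates. Its length is a power of two and is polynomial in $s$. For powers of two $N,N'$, there is an explicit pairwise independent family of maps $[N]\to[N']$, indexed by all bit strings of some length $O(\log NN')$.

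**Normalization.** Use (F2) to find the lexicographically first column basis $\mathcal I$ of $A$. We have $\mathbb R^n=\ker A\oplus\mathbb R^{\mathcal I}$ and $\ker A\subseteq\ker A_i$. So we may restrict every matrix to $\mathcal I\times\mathcal I$, which makes $A$ positive definite.

Let $A_{[k]}$ be the leading $k\times k$ submatrix of $A$, and let $y_k$ be $A_{[k]}^{-1}e_k$ padded with zeros. These vectors form an $A$-orthogonal basis. Scale each by a power of two so that $y_k^TAy_k\in[\frac1{16},\frac14]$, and change to this basis. After depth $O(\log n)$ we therefore have
$$\tfrac1{16}I\preceq A\preceq\tfrac14I$$
in dimension at most $n$. It now suffices to achieve $\|\sum_i w_iA_i-A\|\le\varepsilon/16$.

## 3. Matrix Chernoff in logarithmic depth

**Lemma 2.** Let $Y_1,\dots,Y_T$ be random symmetric $d\times d$ matrices, each uniform on a given list. Assume that $T$ and the list lengths are powers of two, and that the data have total length $n^{O(1)}$. Suppose that
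$$\mathbb EY_t=0,\qquad\|Y_t\|\le1,\qquad\|\mathbb EY_t^2\|\le v:=(\log n)/T .$$
Then in depth $O(\log n)$ we can choose one entry from each list so that $\|\sum_tY_t\|\le C_0\log n$, for a constant $C_0\ge1$.

*Proof.* Let $U$ be the cyclic shift matrix of order $2T+1$, and put
$$M_t=I+U\otimes Y_t+U^2\otimes Y_t^2 .$$
The expansion of $M_t^TM_t$ consists of $I$, two terms of mean zero, and six terms $U^j\otimes Y_t^k$ with $2\le k\le4$. For these $k$ we have $-Y_t^2\preceq Y_t^k\preceq Y_t^2$. Hence $\mathbb EM_t^TM_t\preceq(1+6v)I$.

*Step 1: finding a small product.* For $1\le k\le T$ let $b_k=(1+6v)^k(1+1/T)^{k-1}$, so that $1\le b_k\le n^{10}$. Put
$$\tau=(2T+1)d\,n^{10},\qquad \beta=2T\tau^2,$$
and let $N=n^{O(1)}$ be a power of two exceeding $(2T\beta)^2$ and all the list lengths.

For each dyadic interval of indices, of length $k$, we build a list of $N$ outcome sequences. The ordered products $M$ of the factors $M_t$ along these sequences will satisfy
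$$\operatorname{avg}M^TM\preceq b_kI .$$
For $k=1$, repeat the given list.

To merge two sibling intervals, form all $N^2$ concatenations. They satisfy $\operatorname{avg}M^TM\preceq b_k^2I$, so $\operatorname{avg}\|M\|_F^2\le\tau$. Replace every sequence with $\|M\|_F^2>\beta$ by one that minimizes $\|M\|_F$. At most a $\tau/\beta$ fraction is replaced, so the average of $M^TM$ rises by at most $(\tau^2/\beta)I=I/(2T)$.

Now take $N$ pairwise independent samples from this list. Their average of $M^TM$ differs from the full average by at most $\beta^2/N$ in expected squared Frobenius norm. Try all seeds and keep the best one, whose error is at most $1/(2T)$. The new list has average at most $(b_k^2+1/T)I\preceq b_{2k}I$.

Each merge has constant depth. Every matrix is a product of at most $T$ original factors, so bit lengths stay polynomial over a common denominator. At the root, select a sequence with $\|M\|_F^2\le\tau$.

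*Step 2: a small product gives a small sum.* For the selected sequence write
$$\prod_{t=1}^T(I+zY_t+z^2Y_t^2)=\sum_{k=0}^{2T}E_kz^k,\qquad\text{so that } E_1=\sum_tY_t .$$
Then $M=\sum_kU^k\otimes E_k$. Each $E_k$ is a block of $M$, so $\|E_k\|\le\tau$.

For real $|y|\le1$ we have $|1+\mathrm iy-y^2|^2=1-y^2+y^4\le1$. So every factor of the product is a contraction at $z=\mathrm is$, for $s\in[-1,1]$.

Let $k_0=\lceil\log_2\tau\rceil$ and let $x$ be a real unit vector. On $[-\frac12,\frac12]$, the real polynomial
$$q(s)=\operatorname{Im}\sum_{k\le k_0}(\mathrm is)^k\,x^TE_kx$$
is bounded in absolute value by $1+\tau2^{-k_0}\le2$. Bernstein's inequality states that $|q'(0)|\le(\deg q/a)\max_{[-a,a]}|q|$. It gives $|x^TE_1x|\le4k_0=O(\log n)$. ∎

**Corollary 3.** Let PSD matrices $A_i$ have sum $A\preceq I$, with $\operatorname{Tr}A\le\nu$ and $1\le\nu\le n$. Let $n^{-O(1)}\le\delta\le1$. In depth $O(\log n)$ we can find $w\ge0$ of size $O(\nu\delta^{-2}\log n)$ with $\|\sum_i w_iA_i-A\|\le\delta$.

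*Proof.* Let $R$ be the least power of two with $R\ge2m$, and put $q_i=\lceil R\operatorname{Tr}A_i/(2\nu)\rceil/R$. Then $\sum_i q_i\le1$. Let $X$ equal $A_i/q_i$ with probability $q_i$, and $0$ with the remaining probability. We have
$$\mathbb EX=A,\qquad 0\preceq X\preceq2\nu I,\qquad\mathbb E(X-A)^2\preceq2\nu I .$$
Put $\gamma=\delta/(2C_0)$, and let $T$ be the largest power of two not exceeding $2\nu\gamma^{-2}\log n$. Apply Lemma 2 to $Y_t=\gamma(X_t-A)/(2\nu)$, where the $X_t$ are copies of $X$. It returns outcomes with
$$\Big\|\frac1T\sum_tX_t-A\Big\|\le\frac{2\nu C_0\log n}{\gamma T}\le\delta .\qquad∎$$

Taking $\nu=n$ and $\delta=\varepsilon/16$ proves **Theorem 1(d)**.

## 4. A potential that tolerates large steps

### 4.1 Systems and steps

Let $n^{-O(1)}\le\sigma\le1$. A *$\sigma$-system* is a list of PSD matrices $B_1,\dots,B_m$, not all zero, with
$$\operatorname{Tr}B_i\le\sigma,\qquad\sum_iB_i\preceq\sigma^{-1}I .$$
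Write $B(x)=\sum_i x_iB_i$, so that $\|B(x)\|\le\|x\|_\infty/\sigma$. For $W\succeq0$ define
$$\mu(W)=\max_i\operatorname{Tr}(WB_i)/\sigma .$$
The function $\mu$ is monotone and subadditive, and $\mu(I)\le1$.

If $x$ is a random vector with $\mathbb Exx^T\preceq I$, then
$$\mathbb E\,B(x)WB(x)\preceq\sum_iB_iWB_i\preceq\mu(W)I.\tag{1}$$
The first inequality holds because the matrix $(y^TB_iWB_ky)_{i,k}$ is PSD for every $y$. The second holds because $B_iWB_i\preceq\operatorname{Tr}(WB_i)B_i$.

**Definition.** For an integer $K\ge1$, a *$K$-step* for the system is a rational $m\times s$ matrix $G$, with $s=n^{O(1)}$, such that:

- **(S1)** $\|G\|\le1$;
- **(S2)** $\sum_i\sqrt{\operatorname{Tr}B_i}\,(GG^T)_{ii}\ge\frac1{16}\sum_i\sqrt{\operatorname{Tr}B_i}$;
- **(S3)** $\|B(G\omega)\|\le K$ and $\|G\omega\|_\infty\le K$ for every $\omega\in\Omega_s$.

**Lemma 4.** The identity is a $\lceil1/\sigma\rceil$-step. An $O(\sqrt{\log n})$-step can be computed in depth $O(\log n)$.

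*Proof.* The first claim is immediate. For the second, let $T$ be the least power of four with $T\ge\sigma^{-2}\log n$. Put $\lambda=\lfloor\sqrt{\log n}\rfloor/\sqrt T$, so that $\lambda\le\sigma$.

Write $\omega\in\Omega_{mT}$ as $(\omega_1,\dots,\omega_T)$, with each $\omega_t\in\{\pm1\}^m$. For $h_t$ uniform in $\Omega_m$, let
$$Y_t=\lambda\bigoplus_{\omega\in\Omega_{mT}}\big(B(h_t\circ\omega_t)\oplus\operatorname{diag}(h_t\circ\omega_t)\big).$$
Then $\mathbb EY_t=0$ and $\|Y_t\|\le1$, and (1) gives $\mathbb EY_t^2\preceq\lambda^2I$. Choose the $h_t$ by Lemma 2, and set
$$G=T^{-1/2}\,[\operatorname{diag}h_1\ \cdots\ \operatorname{diag}h_T].$$
We have $GG^T=I$. Both norms in (S3) are at most $C_0\log n/(\lambda\sqrt T)=O(\sqrt{\log n})$. ∎

### 4.2 The potential

Put
$$c_j=2^{\lceil1.5^j\rceil},\qquad a_0=0,\qquad a_j=a_{j-1}+2j^{-2},$$
and note that $a_j<4$. Let $J=O(\log\log n)$ be least with $c_J\ge n^3$. Define the nondecreasing function
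$$\psi(z)=\sum_{j=0}^Jc_j\,(z-a_j)_+^2 .$$

**Lemma 5.** There is an absolute integer constant $C_1$ with the following property. Let $X$ be symmetric with $\mu(\psi(X))\le1$, let $G$ be a $K$-step, and let $\eta=1/(2KJ^2)$. Put $\Delta=\eta B(G\omega)$ for uniform $\omega\in\Omega_s$. Then
$$\mathbb E\operatorname{Tr}\psi(X+\Delta-C_1\eta^2)\le(1+C_1\eta^2)\operatorname{Tr}\psi(X)+C_1\eta^2\sigma\sum_i\operatorname{Tr}B_i .$$
The same holds for $-\Delta$, since $-G$ is also a $K$-step.

*Proof.* We treat each level $j$ separately. By monotonicity of eigenvalues, $Y\preceq Y'$ implies $\operatorname{Tr}Y_+^2\le\|Y'\|_F^2$.

*Level $0$.* We have $X+\Delta\preceq X_++\Delta$ and $\mathbb E\Delta=0$. Also $\mathbb E\|\Delta\|_F^2\le\eta^2\sum_i\operatorname{Tr}B_i^2$ by (1). Therefore
$$\mathbb E\operatorname{Tr}(X+\Delta)_+^2\le\operatorname{Tr}X_+^2+\eta^2\sigma\sum_i\operatorname{Tr}B_i.\tag{2}$$

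*Level $j\ge1$: splitting the spectrum.* Let $P$ project onto the eigenspaces of $X$ with eigenvalue above $a_j-j^{-2}=a_{j-1}+j^{-2}$, and let $Q=I-P$. With $\beta_j=j^4/c_{j-1}$ we have $P\preceq\beta_j\psi(X)$. Hence
$$\mu(P)\operatorname{Tr}P\le\beta_j^2\operatorname{Tr}\psi(X).\tag{3}$$
The square in (3) is what permits doubly exponential coefficients $c_j$.

Let $Y=Q(a_j-X)Q$, so that $Y\succeq j^{-2}Q$. Let $R$ be its pseudoinverse, so that $\|R\|\le j^2$. We claim that
$$\mu(R)\le\kappa:=1+\sup_{k\ge1}(k+1)^2\beta_k<\infty.\tag{4}$$
Consider an eigenvalue $z\le a_j-j^{-2}$ of $X$. If $z\le1$, then $1/(a_j-z)\le1$. Otherwise
$$a_k-k^{-2}<z\le a_{k+1}-(k+1)^{-2}$$
for some $1\le k<j$, and then $1/(a_j-z)\le(k+1)^2\le(k+1)^2\beta_k\psi(z)$. Thus $R\preceq I+(\kappa-1)\psi(X)$, which proves (4).

*Completing the square.* Put $E=(X-a_j)_+$. Then $X-a_j\preceq E-Y$. By (S3) we have $\|\Delta\|\le1/(2j^2)$, so $Q\Delta Q\preceq Y/2$. Expanding $C^TC\succeq0$ for $C=(Y/2)^{1/2}-(2R)^{1/2}\Delta P$ gives
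$$P\Delta Q+Q\Delta P\preceq Y/2+2P\Delta R\Delta P .$$
Adding these three inequalities yields
$$X+\Delta-a_j\preceq E+P\Delta P+2P\Delta R\Delta P .$$
By (1) and (4), $\mathbb E\Delta R\Delta\preceq\kappa\eta^2I$. Therefore
$$X+\Delta-a_j-2\kappa\eta^2\preceq E+\Xi,\tag{5}$$
where
$$\Xi=P\Delta P+2\Xi',\qquad\Xi'=P(\Delta R\Delta-\mathbb E\Delta R\Delta)P .$$
Note that $\mathbb E\,\Xi=0$.

*The variance of $\Xi$.* By (1), $\mathbb E\|P\Delta P\|_F^2\le\eta^2\mu(P)\operatorname{Tr}P$.

For any matrix $M$, 4-wise independence gives
$$\operatorname{Var}(\omega^TM\omega)=\sum_{i<k}(M_{ik}+M_{ki})^2\le2\|M\|_F^2 .$$
Also $\|G^TMG\|_F\le\|M\|_F$ by (S1). Apply these facts to each entry of $P\Delta R\Delta P$. With $\Sigma=\sum_iB_iPB_i$, we get
$$\mathbb E\|\Xi'\|_F^2\le2\eta^4\sum_{i,k}\|PB_iRB_kP\|_F^2=2\eta^4\operatorname{Tr}(\Sigma R\Sigma R).$$
By (1), $\|\Sigma\|\le\mu(P)$ and $\operatorname{Tr}\Sigma=\operatorname{Tr}(P\sum_iB_i^2)\le\operatorname{Tr}P$. Since $\eta\|R\|\le\frac12$, it follows that $\mathbb E\|\Xi'\|_F^2\le\frac12\eta^2\mu(P)\operatorname{Tr}P$. Hence
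$$\mathbb E\|\Xi\|_F^2\le6\eta^2\mu(P)\operatorname{Tr}P .$$

*Summing the levels.* Combining this with (3) and (5) gives
$$\mathbb E\operatorname{Tr}(X+\Delta-a_j-2\kappa\eta^2)_+^2\le\operatorname{Tr}(X-a_j)_+^2+6\eta^2\beta_j^2\operatorname{Tr}\psi(X).$$
Multiply by $c_j$, sum over $j\ge1$, and add $c_0=2$ times (2). The series $\sum_{j\ge1}c_j\beta_j^2$ converges, because $c_j\beta_j^2\le2j^8\,2^{-1.5^{j-1}/2}$. Any integer $C_1\ge\max(2\kappa,\,6\sum_{j\ge1}c_j\beta_j^2)$ works. ∎

The circuit will use a polynomial in place of $\psi$.

**Lemma 6.** Let $\rho$ be a constant and $\eta\ge(\log n)^{-O(1)}$. There is an explicit rational polynomial $\tilde\psi$ of degree $(\log n)^{O(1)}$ with
$$\psi(z-\eta^2)\le\tilde\psi(z)\le\psi(z)+n^{-2}\qquad\text{for }|z|\le\rho .$$

*Proof.* Let $\bar\xi$ be the average of $d$ independent variables in $\{\pm\rho\}$, each with mean $z$. Put
$$\tilde\psi(z)=\mathbb E\,\psi(\bar\xi-\eta^2/2)+n^{-2}/2 .$$
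This is a Bernstein polynomial of degree at most $d$ in $z$. By Hoeffding's inequality, $|\bar\xi-z|\le\eta^2/2$ except with probability $2e^{-d\eta^4/(8\rho^2)}$. On $(-\infty,\rho]$ the function $\psi$ is nondecreasing and lies in $[0,n^{O(1)}]$. So $d=O(\eta^{-4}\log n)$ suffices. ∎

## 5. From steps to optimal-size sparsifiers

In this section $K\le\log n$. The algorithm may *request* a $K$-step for a system, and any valid answer of polynomial bit length will do. Put
$$L=256(6C_1+5)+4,\qquad\alpha=1-1/L,\qquad C_2=L(C_1+8).$$

**Lemma 7 (one stage).** Let $A_i\succeq0$ with $\sum_i A_i\preceq\frac12I$. Let the rationals $\theta,S$ satisfy $n^{-O(1)}\le\theta\le1/(2C_2)$ and $1\le\theta S\le n^2$. Suppose that
$$\sum_i\sqrt{\operatorname{Tr}A_i}\le S,\qquad\sum_i\operatorname{Tr}A_i\le\theta S .$$
Then we can find $w\ge0$ with
$$\Big\|\sum_i(w_i-1)A_i\Big\|\le C_2\theta,\qquad\sum_i\sqrt{w_i\operatorname{Tr}A_i}\le\alpha S .$$
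This takes at most $4K^2J^4$ rounds. Each round makes one request, for an $(L\theta)$-system, and has further depth $O(\log\log n)$.

*Proof.* Put $\sigma=L\theta$, $\nu=\theta S$ and $\eta=1/(2KJ^2)$. Take $\tilde\psi$ from Lemma 6 with $\rho=2C_1+11$. The state is a pair $(w,u)$, initially $(\mathbf1,0)$. Define
$$Z=\sigma^{-1}\sum_i(w_i-1)A_i,\qquad W=\tilde\psi(Z-u)+\tilde\psi(-Z-u),$$
$$\mathsf t=\sum_iw_i\operatorname{Tr}A_i,\qquad\mathsf s=\sum_i\sqrt{w_i\operatorname{Tr}A_i},\qquad\Phi=\operatorname{Tr}W+\mathsf t+\sigma\mathsf s .$$

While $\mathsf s>\alpha S$, perform the following round.

1. Call $i$ *active* if $b_i:=w_i\operatorname{Tr}((I+W)A_i)\le\sigma^2$. Put $B_i=w_iA_i/\sigma$ for active $i$, and $B_i=0$ otherwise. Request a $K$-step $G$ for this system.
2. For each $\omega\in\Omega_s$ form a candidate state. Multiply each active $w_i$ by $1+\eta(G\omega)_i$, which lies in $[\frac12,\frac32]$. Round all weights down to multiples of the largest power of two not exceeding $\sigma\eta^2$. Increase $u$ by $(C_1+2)\eta^2$.
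3. Compute $\Phi$ for every candidate to within $\eta^2/2$. Move to the candidate with the smallest computed value.

We prove by induction that after $r$ rounds
$$\Phi\le(L+2-3r\eta^2)\nu\qquad\text{and}\qquad\|Z\|\le C_1+8.\tag{6}$$
Initially $Z=0$ and $\operatorname{Tr}W\le2/n$, so (6) holds.

Suppose that (6) holds and the loop continues, so that $\sigma\mathsf s>(L-1)\nu$. Inductively $r\le\eta^{-2}$, so $u\le C_1+2$ and Lemma 6 gives $W\succeq0$. Then (6) forces
$$r<\eta^{-2}\qquad\text{and}\qquad\operatorname{Tr}W+\mathsf t\le3\nu .$$
Use primes for the quantities of a candidate. Since $\eta^{-2}$ is an integer, $u'\le C_1+2$.

*The request is valid.* By (6), $\sum_i w_iA_i\preceq(\frac12+C_2\theta)I\preceq I$. An inactive $i$ has $b_i\ge\max(\sigma^2,w_i\operatorname{Tr}A_i)\ge\sigma\sqrt{w_i\operatorname{Tr}A_i}$. Moreover $\sum_i b_i\le\mathsf t+\operatorname{Tr}W\le3\nu$. Hence
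$$\sigma\sum_{i\text{ active}}\sqrt{w_i\operatorname{Tr}A_i}\ge(L-4)\nu.\tag{7}$$
So the $B_i$ form a $\sigma$-system, and $\mu(W)\le1$ by the definition of activity.

*The spectral term.* Let $\Delta=\eta B(G\omega)$. Rounding changes $Z+\Delta$ by at most $\eta^2$ in norm. In particular $\|Z'\|\le C_1+9$, so Lemma 6 applies to every candidate.

Put $X_\pm=\pm Z-u-\eta^2$. Lemma 6 gives $\psi(X_+)+\psi(X_-)\preceq W$, and it also gives
$$\operatorname{Tr}W'\le\sum_\pm\operatorname{Tr}\psi(X_\pm\pm\Delta-C_1\eta^2)+2/n .$$
Apply Lemma 5 to both signs. For uniform $\omega$,
$$\mathbb E\operatorname{Tr}W'\le\operatorname{Tr}W+C_1\eta^2(\operatorname{Tr}W+2\mathsf t)+2/n\le\operatorname{Tr}W+(6C_1+1)\eta^2\nu .$$

*The other terms.* Rounding down can only decrease $\mathsf t'$ and $\mathsf s'$, so $\mathbb E\mathsf t'\le\mathsf t$. For $|y|\le\frac12$ we have $\sqrt{1+y}\le1+y/2-y^2/16$. Together with (S2) and (7), this gives
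$$\mathbb E\,\sigma\mathsf s'\le\sigma\mathsf s-(L-4)\eta^2\nu/256 .$$

*Closing the induction.* By the choice of $L$, we get $\mathbb E\Phi'\le\Phi-4\eta^2\nu$. Since $\nu\ge1$, the selected candidate has $\Phi'\le\Phi-3\eta^2\nu$.

In particular $\operatorname{Tr}W'\le(L+2)n^2\le c_J$. So every eigenvalue $\lambda$ of $\pm Z'$ satisfies $\psi(\lambda-u'-\eta^2)\le c_J$. This implies $\lambda\le u'+\eta^2+a_J+1\le C_1+8$, which proves (6).

The loop therefore stops within $\eta^{-2}=4K^2J^4$ rounds, with error $\sigma\|Z\|\le C_2\theta$.

*Depth.* Evaluating $\tilde\psi$ on a matrix has depth $O(\log\log n)$. The square roots are needed only to inverse-polynomial accuracy, so they can be found by comparing all grid values in parallel. Everything else has constant depth, and the rounding keeps bit lengths polynomial. ∎

**Proposition 8.** An $\varepsilon$-sparsifier of size $O(n/\varepsilon^2)$ can be computed with $O(K^2(\log\log n)^5)$ successive requests and further depth
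$$O\big(\log n+K^2(\log\log n)^6\big).$$
Every request is for a $\sigma$-system with $\Omega(\varepsilon/(\log\log n)^2)\le\sigma\le\varepsilon$.

*Proof.* Normalize as in §2, and put $\delta=\varepsilon/(16(2+4C_2))$. Fix an integer $C_3\ge\sup_{k\ge0}(1+k^2)\alpha^k$. Let $k_0=O(\log\log n)$ be least with $\alpha^{k_0}\le1/\log n$. For $|k|\le k_0$ set
$$S_k=C_3\alpha^kn/\delta,\qquad\theta_k=\delta/(1+k^2).$$
Then $1\le\theta_kS_k\le n^2$.

The algorithm keeps a list of *working terms*, each a nonnegative multiple of an input matrix.

1. Apply Corollary 3 with $\nu=n$ and error $\delta$. The resulting terms are the working terms.
2. For $k=-k_0,\dots,k_0$:
   - if $k>0$, permanently set aside all working terms of trace greater than $\theta_k^2$;
   - then, if $k<k_0$, reweight the working terms by Lemma 7 with parameters $(\theta_k,S_k)$.
3. Apply Corollary 3 to the working terms, with $\nu=C_3n/\log n$ and error $\delta$. Output the result together with the terms set aside.

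*Error.* The accumulated error never exceeds
$$2\delta+C_2\sum_k\theta_k\le(2+4C_2)\delta=\varepsilon/16 .$$
Inductively, then, the working terms always sum to at most $\frac12I$, and their total trace is at most $n$.

*The remaining hypotheses of Lemma 7.* After step 1 there are $O(n\delta^{-2}\log n)$ terms. By Cauchy–Schwarz, the square roots of their traces sum to $O(n\sqrt{\log n}/\delta)\le S_{-k_0}$. Each stage multiplies this bound by $\alpha$, so the sum is at most $S_k$ at iteration $k$.

For $k\le0$, the total trace is at most $n\le\theta_kS_k$, by the choice of $C_3$. For $k>0$, each remaining term has trace at most $\theta_k^2$, so the total trace is again at most $\theta_kS_k$. At $k=k_0$ this is at most $C_3n/\log n$, as step 3 requires.

*Size.* Iteration $k>0$ sets aside at most $S_k/\theta_k=C_3(1+k^2)\alpha^kn/\delta^2$ terms. These bounds sum to $O(n/\delta^2)$. Step 3 contributes another $O(n/\delta^2)$ terms.

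There are $O(\log\log n)$ stages, each with $\sigma=L\theta_k$. The stated resource bounds follow. ∎

**Proof of Theorem 1(b).** Answer each request by Lemma 4, with $K=O(\sqrt{\log n})$. There are $O(\log n\,(\log\log n)^5)$ requests, each of depth $O(\log n)$. ∎

**Proof of Theorem 1(c).** Answer each request with the identity, so that $K=O((\log\log n)^2/\varepsilon)$. The depth is $O(\log n+\varepsilon^{-2}(\log\log n)^{10})=O(\log n)$. ∎

## 6. Better steps when $\sigma$ is small

Fix a $\sigma$-system with $\sigma\le(\log n)^{-1/3}$, and write $\Omega=\Omega_m$. We construct a low-depth pessimistic estimator whose success yields an $O((\log n)^{5/12})$-step.

### 6.1 A filter

Let $H_{ik}=\operatorname{Tr}(B_iB_k)$. This Gram matrix has nonnegative entries and row sums at most $1$, so $0\preceq H\preceq I$. Also $H_{ii}\le\sigma^2$. Put
$$D=\lfloor(\log n)^{1/3}\rfloor\le1/\sigma,\qquad F=(I-H)^D .$$
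Then $0\preceq F\preceq I$, $FHF\preceq I/D$, and $(I-F)^2\preceq I-F\preceq DH$. Consequently
$$\|B(Fx)\|_F^2\le\|x\|^2/D,\qquad\|(I-F)e_i\|^2\le1-F_{ii}\le1/D.\tag{8}$$

For $\omega\in\Omega$ and $g\in\mathbb R^m$, let $X_\omega(g)=B(F(\omega\circ g))$. Let $\mathcal L$ consist of the following $2m|\Omega|$ linear maps, where matrices carry the Frobenius norm:
$$g\mapsto X_\omega(g)\,(B_i/\sigma)^{1/2},\qquad g\mapsto\big((I-F)(\omega\circ g)\big)_i .$$
By (1) and (8), every $\Lambda\in\mathcal L$ satisfies
$$\|\Lambda\|^2\le1/D,\qquad\text{and}\qquad\mathbb E\|\Lambda\xi\|^2\le1\ \text{ whenever }\ \mathbb E\xi\xi^T\preceq I.\tag{9}$$

Put $V_0=|\Omega|(n+2m)$. Let $p=\Theta(\log n)$ be the least even integer with $2^p\ge V_0$. Set
$$M=p/D\ge1,\qquad K_0=\lceil(2^8Mp)^{1/4}\rceil=O((\log n)^{5/12}),$$
and define
$$V(g)=V_0+\sum_{\omega\in\Omega}\operatorname{Tr}\big(X_\omega(g)/K_0\big)^p+\sum_{\Lambda\in\mathcal L}\big(\|\Lambda g\|^2/M\big)^p .$$
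For a map of the first kind, $\|\Lambda g\|^2=\operatorname{Tr}(X_\omega(g)^2B_i)/\sigma$. So $V$ is a polynomial with rational coefficients.

**Lemma 9.** Let $\ell=2^{10p+1}m^3$, which is $n^{O(1)}$. Suppose that $V(g)\le2^{8p}$. Let $\xi\in\{0,\pm1\}^m$ be random with $\mathbb E\xi=0$ and $\mathbb E\xi\xi^T\preceq I$. Then
$$\mathbb EV(g+\xi/\ell)\le(1+4p/\ell^2)\,V(g).$$

*Proof.* The hypothesis gives $\|X_\omega(g)\|\le2^8K_0$ and $\|\Lambda g\|^2\le2^8M$. In particular $\mu(X_\omega(g)^2)\le2^8M$.

Expand $V(g+s\xi)$ in powers of $s$. The linear coefficient has mean zero. We show that the quadratic coefficient has mean at most $3pV(g)$.

*Terms from $\mathcal L$.* Put $y=\|\Lambda g\|^2$. The quadratic coefficient is
$$M^{-p}\big[p\,y^{p-1}\|\Lambda\xi\|^2+2p(p-1)\,y^{p-2}\langle\Lambda g,\Lambda\xi\rangle^2\big].$$
By (9), $\mathbb E\langle\Lambda g,\Lambda\xi\rangle^2\le y/D$. So the mean of this coefficient is at most
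$$(y/M)^{p-1}\Big(\frac pM+\frac{2p^2}{DM}\Big)\le3p\big(1+(y/M)^p\big).$$

*Trace terms.* Put $X=X_\omega(g)$ and $\Delta=X_\omega(\xi)$. The quadratic coefficient of $\operatorname{Tr}(X+s\Delta)^p$ is
$$\frac p2\sum_{j+k=p-2}\operatorname{Tr}(X^j\Delta X^k\Delta).$$
In an eigenbasis of $X$, each trace equals $\sum_{a,b}\lambda_a^j\lambda_b^k\Delta_{ab}^2$. For $x,y\ge0$ and $0\le r\le\min(j,k)$ we have
$$x^jy^k+x^ky^j\le x^ry^{p-2-r}+x^{p-2-r}y^r .$$
So for even $r\le\min(j,k)$, the symmetry of $\Delta$ and (1) give
$$\mathbb E\operatorname{Tr}(X^j\Delta X^k\Delta)\le\mathbb E\operatorname{Tr}(X^{p-2-r}\Delta X^r\Delta)\le\mu(X^r)\operatorname{Tr}X^{p-2-r}.$$
Use $r=0$ for the four pairs with $\min(j,k)\le1$, and $r=2$ for the others. Write $\bar X=X/K_0$. After division by $K_0^p$, the mean coefficient is at most
$$2p\operatorname{Tr}\bar X^{p-2}+\frac{2^8Mp^2}{2K_0^4}\operatorname{Tr}\bar X^{p-4}\le3p\,(n+\operatorname{Tr}\bar X^p).$$
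Summing over all terms gives $3pV(g)$, by the definition of $V_0$.

*Higher orders.* For complex $|s|\le1/m$, (8) and (9) give $|s|\,\|\Delta\|\le1$ and $|s|\,\|\Lambda\xi\|\le1$. On this disc the polynomial $s\mapsto V(g+s\xi)$ therefore has modulus at most $V_0(1+289^p)\le2^{10p}$. By Cauchy's estimate, its terms of degree at least three contribute at most $2^{10p+1}(m/\ell)^3=\ell^{-2}$ at $s=1/\ell$. This is at most $pV(g)/\ell^2$. ∎

### 6.2 The estimator

**Lemma 10.** Let $T=\ell^2$ and $K=2^8K_0$. There is a function $\Gamma$, from sequences over $\Omega$ of length at most $T$ to $[0,1]$, with the following properties.

1. $\Gamma(\emptyset)\le0.8$.
2. $\mathbb E_{h\in\Omega}\,\Gamma(h_1,\dots,h_{t-1},h)\le\Gamma(h_1,\dots,h_{t-1})$.
3. Every sequence $(h_1,\dots,h_T)$ with $\Gamma(h_1,\dots,h_T)<1$ determines a $K$-step.

Given the system and the sequence, both $\Gamma$ and the step are computable in depth $O(\log\log n)$.

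*Proof.* Let $g_0=0$. Put $g_{t,i}=g_{t-1,i}+h_{t,i}/\ell$ if $|g_{t-1,i}|<1$, and $g_{t,i}=g_{t-1,i}$ otherwise. Thus each coordinate is a walk stopped at $\pm1$.

Round each nonzero $\sqrt{\operatorname{Tr}B_i}$ down to a power of two, and normalize the results to a probability vector $\pi$. Define
$$U_t=2^{-8p}\Big(1+\frac{4p}T\Big)^{T-t}V(g_t)+2\Big(1-\frac1T\Big)^{T-t}\sum_i\pi_i(1-g_{t,i}^2),$$
and let $\Gamma(h_1,\dots,h_t)=\min(1,U_t)$.

*Property 1.* We have $U_0\le2^{-7p}e^{4p}+2/e<0.8$.

*Property 2.* This is trivial if $U_{t-1}\ge1$. Otherwise $V(g_{t-1})\le2^{8p}$, so Lemma 9 controls the first term of $U_t$. For the second term,
$$\mathbb E(1-g_{t,i}^2)=1-g_{t-1,i}^2-\frac{\mathbf 1[|g_{t-1,i}|<1]}T\le\Big(1-\frac1T\Big)(1-g_{t-1,i}^2).$$
Hence $\mathbb EU_t\le U_{t-1}$.

*Property 3.* Suppose that $U_T<1$, and write $g=g_T$. Then $V(g)<2^{8p}$ and $\sum_i\pi_ig_i^2>\frac12$. Take $G=F\operatorname{diag}(g)$, which satisfies (S1).

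By (8), $(GG^T)_{ii}\ge F_{ii}^2g_i^2\ge g_i^2/4$. The rounding in $\pi$ loses at most another factor of two, so (S2) holds.

Finally $G\omega=F(\omega\circ g)$. The bound on $V(g)$ gives $\|B(G\omega)\|\le2^8K_0$ and $\|G\omega\|_\infty\le1+16\sqrt M\le K$. This is (S3).

*Depth.* Each $g_{t,i}$ is found in constant depth from the prefix sums of $h_{1,i},h_{2,i},\dots$, by locating the first sum of absolute value $\ell$. Scalar powers have constant depth. The matrix powers have exponents $D,p=O(\log n)$, and so have depth $O(\log\log n)$. ∎

## 7. The catalytic algorithm

We now prove **Theorem 1(a)**. If $\varepsilon\ge(\log n)^{-1/3}$, it follows from part (c) and (F3). So assume $\varepsilon<(\log n)^{-1/3}$.

Lemma 10 then applies to every request in Proposition 8, with $K=O((\log n)^{5/12})$. Let $q$ be the bound on the number of requests, and let $N$ be the least power of two with $N\ge400qT^3$.

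**A circuit with advice.** An *advice string* consists of $qT$ blocks $f_{k,t}$, for $k\le q$ and $t\le T$, in lexicographic order. Each block is a seed of $b=O(\log n)$ bits for a pairwise independent map $[N]\to\Omega$.

Let $\Gamma_k$ be the estimator for the $k$-th request, and put
$$\bar\Gamma_{k,t}=\frac1N\sum_{j=1}^N\Gamma_k\big(f_{k,1}(j),\dots,f_{k,t}(j)\big).$$
The circuit answers request $k$ using the sequence $(f_{k,t}(j))_{t\le T}$ whose final value of $\Gamma_k$ is least. All $N$ sequences are evaluated in parallel, so an answer has depth $O(\log\log n)$. The entire circuit has depth
$$O\big(\log n+(\log n)^{5/6}(\log\log n)^6\big)=O(\log n).$$

Call block $(k,t)$ *bad* if request $k$ is made and
$$\bar\Gamma_{k,t}>\bar\Gamma_{k,t-1}+\frac1{10T}.$$
The circuit also outputs a flag for each block, saying whether it is bad. That flag depends only on the input, the block itself and the earlier blocks. All registers have fixed lengths, so the circuit is defined on every advice string. We never rely on its behaviour after the first bad block.

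We need two facts.

- **(A)** *If no block is bad, the circuit outputs a sparsifier of size $O(n/\varepsilon^2)$.* By induction on $k$, request $k$ is valid and $\bar\Gamma_{k,T}\le0.9$. So Lemma 10 shows that it is answered by a $K$-step, and Proposition 8 applies.

- **(B)** *If no block before $(k,t)$ is bad, then at most $2^b/(4qT)$ values of $f_{k,t}$ are bad.* Request $k$, if made, is valid by the same induction. For a uniform seed, $\bar\Gamma_{k,t}$ is an average of $N$ pairwise independent variables in $[0,1]$. Its mean is at most $\bar\Gamma_{k,t-1}$, by Lemma 10. Chebyshev's inequality bounds the bad fraction by $100T^2/N\le1/(4qT)$.

**Using or compressing the tape.** By part (b), the problem has a deterministic polynomial-time algorithm. Let $P=n^{O(1)}$ bound its space in bits. View the catalytic tape as $P$ advice strings, followed by a separate region used to evaluate the circuit by (F3).

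Test the strings one at a time. If some string has no bad block, print the circuit's output on it. This output is correct by (A), and the tape is unchanged.

Otherwise, compress every string in place as follows.

1. Find the position $a$ of its first bad block.
2. Enumerate the $2^b$ possible values of that block on the work tape, and evaluate its flag on each. This gives the rank $r$ of the actual value among the bad values.
3. Copy the last block of the string into position $a$.
4. Write the pair $(a,r)$ in the last block.

By (B), there are at most $qT\cdot2^b/(4qT)=2^{b-2}$ possible pairs $(a,r)$. So step 4 leaves the final bit of the string free.

We now have $P$ free bits at known positions. Use them to run the deterministic algorithm, and print its sparsifier.

To restore a string, read $(a,r)$. The blocks before position $a$ are intact, so the same enumeration recovers the original value of block $a$. Copy block $a$ back to the last position, and then write the recovered value at position $a$. This also works when $a$ is the last position.

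The work tape holds only a constant number of blocks and counters, together with the work space for (F3). There are polynomially many circuit evaluations, and each takes polynomial time. The machine therefore uses $O(\log n)$ work space, runs in polynomial time, and restores every initial tape. ∎
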